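# The Optimal Time–Space Tradeoff for Dynamic Predecessor Search

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a dynamic ordered dictionary for up to $n$ keys from a universe of size $U=n^{1+\Theta(1)}$. For every $R$ between $n^{1-\varepsilon}$ and $n$, it occupies $\log\binom Un+R$ bits and supports insertions, deletions and predecessor queries on the word RAM in amortized expected time
$$O(\log\log n+\log(n/R)).$$
Both terms match known cell-probe lower bounds. In particular, the speed of a van Emde Boas tree is compatible with redundancy $n/\operatorname{polylog}n$, which answers a question of Kuszmaul, Liang and Zhou. Even for unordered dictionaries, published constructions matched the lower bound only for $R\ge n/\operatorname{polylog}n$.

The main building block is a *funnel*, which gathers the free space of $k$ resizable arrays into one place in $O(\log k)$ time per resize. It routes free cells through a balancing network. The state of that network costs essentially no memory, because it encodes part of the stored data.

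## 1 Introduction

How much memory must a search structure waste in order to be fast? An **ordered dictionary** maintains a set $S\subseteq[U]$ of at most $n$ keys under insertions and deletions, and answers membership, predecessor and successor queries. If it uses $\log\binom Un+R$ bits, then $R$ is its **redundancy**. Throughout, $U=n^{1+\Theta(1)}$ and machine words have $w=\Theta(\log n)$ bits.

Two cell-probe lower bounds apply. Predecessor queries need $\Omega(\log\log n)$ expected time in linear space [PT06, PT07]. With redundancy $R<n$, even an unordered dictionary needs $\Omega(\log(n/R))$ expected time per operation [LLYZ23b, Theorem 1.2].

For unordered dictionaries, the optimal tradeoff is known for $R\ge n/\operatorname{polylog}n$ [BFK+22, LLYZ23b, LLYZ24]. For ordered dictionaries, time $O(\log\log n)$ is known with redundancy $O(n)$ [PV17].

Kuszmaul, Liang and Zhou [KLZ26] reach redundancy $n/2^{(\log n)^{1/3-o(1)}}$ in time $O(\log n/\log\log n)$, and also support rank and select. Their time grows with the cube of $\log(n/R)$. They ask whether predecessor search in $O(\log\log n)$ time is possible with redundancy $n/\operatorname{polylog}n$, and whether redundancy can be made polynomially small. Later work treats redundancy $\Omega(n)$ [Dom26a, Dom26b], lower bounds for small sets [DA26], and space close to the gap entropy [BHK+26].

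**The concatenation bottleneck.** A succinct dictionary cuts its keys into small buckets, whose encodings grow and shrink. To reach redundancy $n/2^L$, it must pack $2^{\Omega(L)}$ of these together, without gaps and without pointers. The standard tool is the adapter of [LLYZ23a], which packs two resizable arrays at logarithmic cost per resize. A tree of adapters pays that logarithm at each of its $L$ levels.

Placements that move only $O(L)$ words in total do exist [BKP+22]. Finding those words quickly, however, seems to require a directory, and there is no room for one.

**This paper: An optimal tradeoff.** We show that the two lower bounds can be met together.

**Theorem 1.1.** *For $U=n^{1+\Theta(1)}$ there is a constant $\varepsilon>0$ such that, for every $n^{1-\varepsilon}\le R\le n$, there is an ordered dictionary on the word RAM with the following properties.*

- *Insertions and deletions take amortized expected time $O(\log\log n+\log(n/R))$.*
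- *Queries are always answered correctly, in expected time $O(\log\log n+\log(n/R))$.*
- *At any given time, with probability $1-2^{-n^{\Omega(1)}}$, it occupies at most $\log\binom Un+R$ bits. This includes all tables, random bits and working space.*

Thus $O(\log\log n)$ time allows redundancy $n/\log^c n$ for every constant $c$, and $O(\log n)$ time allows redundancy $n^{1-\varepsilon}$. For $R\le n/\log n$ the time is $O(\log(n/R))$. Together with the results above, this also settles the tradeoff for unordered dictionaries down to $R=n^{1-\varepsilon}$.

The lower bound of [LLYZ23b] assumes a worst-case space bound. It still applies, because in the cell-probe model we can rebuild with fresh randomness whenever our bound would be exceeded.

Our result is narrower than [KLZ26] in two respects: $n$ is a fixed capacity, and we do not support rank and select.

**The main technical building block: Packing at optimal cost.** The theorem follows from a way of storing variable-length records.

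**Proposition 1.2** (Summarized version of Proposition 2.3). *Let $\log w\le L\le\varepsilon_0\log n$ for a small constant $\varepsilon_0$. Records of $O(L)$ words each, with total capacity $n$ words, can be stored with $O(n/2^L)$ wasted bits. A record can be read, or rewritten with one word more or less, in expected time $O(L)$.*

To prove it, we send each newly freed cell along one path of a balancing network, at constant cost per layer (Section 3). Words are moved along this path, and the flows on the wires determine where they lie. The flows are correlated, so storing them directly would waste space. Instead we add noise to them, arranged so that the whole state of the network is uniformly random. We then use stored data as the source of this randomness.

Two difficulties remain. The flows must be computable from the state, which requires range sums that are too slow to update at every layer. We therefore encode the state so that an update usually touches only a part that no range sum depends on (Section 4). Also, the data hidden in the state is slow to decode. We use networks whose sizes grow doubly exponentially, so that each hides only a tiny fraction of the data beneath it (Sections 5 and 6).

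**Sources of the ideas.** Designing a history-independent layout first and compressing it afterwards is the approach advocated in [KLZ26]. We use the stable matchings of [BKP+22, LLYZ24] and a fixed-size form of the spillover trees of [Păt08]. Balancers come from [AHS94], their random initialization from [HT06], and their commutativity from rotor-routing [HLM+08]. Using data as randomness is bits-back coding [FH97], and encoding data in the order of keys is familiar from implicit data structures [Mun86]. Mixing a fixed supply of data into a variable-length structure also appears in the static dictionary of [HLY+25].

## 2 Preliminaries and Formalization of Proposition 1.2

**Preliminaries.** Logarithms are base 2, $[m]=\{0,\dots,m-1\}$, and $n$ is large. The sequence of operations is independent of our random choices.

Let $\Lambda=\lceil\delta\log n\rceil$. The constant $\delta$ is small enough that $U/n\ge2^{2\Lambda}$ and that our lookup tables, of $2^{O(\Lambda)}$ words, take at most $n^{0.1}$ bits. Let $L$ be an integer with $\log w\le L\le\varepsilon_1\Lambda$. We choose the constant $\varepsilon_1$ last, so that every quantity written as $2^{O(L)}$ is at most $2^{\Lambda/4}$. A quantity is **negligible** if it is at most $2^{O(L)-\Lambda}$.

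Our structure consists of blocks that share one layout with $2^{O(L)}$ positions. Each position is a **cell** with its own alphabet of size $2^{O(w)}$, and is charged the logarithm of that size. This is justified by [DPT10]: an array of $m$ symbols from $\Sigma$ can be stored in $\lceil m\log|\Sigma|\rceil$ bits with constant-time reads and writes, given $O(\log m)$ precomputed words. We keep one such array for each position.

Fix $q$ with $2^{2\Lambda}\le q\le2^{O(w)}$. An **item** is an element of $[q]$, and an **item cell** holds one item.

**Lemma 2.1** (Stable matchings; [LLYZ24, Section 3.1], after [BKP+22]). *Fix $m$ possible balls and $m$ possible bins. There is a random rule that assigns a bijection to every equal-sized pair of a ball set and a bin set. It is computable in $O(m^2)$ time from $O(m^2)$ random words. For two fixed pairs that differ in $O(1)$ elements, the expected number of balls matched differently is $O(\log m)$.*

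Suppose that $m\le2^{O(L)}$ and that the pairs that occur are described by $O(\Lambda)$ bits. Then we can **tabulate** the matching: a table returns the bin of any ball in constant time, and lists the changes between neighboring pairs.

**Lemma 2.2** (Label trees). *Consider a complete binary tree with $2^{O(L)}$ leaves, where leaf $i$ holds a symbol from an alphabet $\Sigma_i$ of size $2^{O(\Lambda)}$. Each node has one of at most $2^\Lambda$ labels. The label of a leaf is a function of its symbol, and that of an internal node is a function of its children's labels.*

*The tree can be stored in $\sum_i\log|\Sigma_i|$ bits plus a negligible amount. Reading a label, and reading or changing a leaf, take time proportional to the depth. The alphabets of the cells do not depend on the labeling functions.*

*Proof.* We give each node a symbol that determines its label. Let $K$ be the number of possible pairs of symbols at its children. If $K\le2^{3\Lambda}$, its symbol is the pair itself.

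Otherwise put $M=\lfloor K/2^{2\Lambda}\rfloor$. Partition the pairs by the label that they give the node, and cut each class into groups of size $M$ and at most one smaller group. The node's symbol is the group, from an alphabet of size $K'=\lfloor K/M\rfloor+2^\Lambda\le2^{3\Lambda}$. The position within the group is stored in a cell of size $M$. Since $MK'\le K(1+2^{-\Lambda})$, the loss is $O(2^{-\Lambda})$ bits.

The root's symbol is stored in a cell. Using tables, we decode a path from the top and encode it from the bottom. ∎

**The main technical building block.** Let $b=\Theta(L)$ and $N=n/b$. Fix $F\le2^{O(L)}$ and a length function $\ell:[F]\to\{0,\dots,O(L)\}$. A **record** is a header $f\in[F]$ followed by $\ell(f)$ items.

**Proposition 2.3** (Record store). *One can maintain $N$ records, initially of length zero, whose total length $n_T$ never exceeds $n$. The store also provides a **loan array** of at least $(1-w^{-2})(n-n_T)$ items, which grows and shrinks at its end.*

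- *Reading a record, or replacing it by one whose length differs by at most one, takes expected time $O(L)$.*
- *Reading or writing an entry of the loan array takes expected time $O(1)$.*
- *At any given time, with probability $1-2^{-n^{\Omega(1)}}$, the total space is at most $N\log F+n\log q+O(n2^{-L})$ bits.*

We will assume that $\sqrt N$ is a multiple of a block size $B=2^{O(L)}$. This raises $n$ by $O(n^{0.6})$, which our space bounds absorb.

## 3 The (Uncompressed) Routing Network

Fix a power of two $k$ with $w\le k\le2^{O(L)}$. Put
$$X=k^4,\qquad P=w^7,\qquad \mu=\lfloor(\log w)/8\rfloor .$$

**Layers.** The network is a layered acyclic graph of wires and gates. The wires of a layer are addressed by all binary strings of one length, and $|e|$ denotes the length of the address of $e$. There are three kinds of layers.

- Layer 0 consists of $2k$ **sources**. The address of source $i$ is the binary representation of $i$, reversed.
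- A **split layer** has, for each wire $\alpha$ of the previous layer, a splitter with outputs $\alpha0$ and $\alpha1$.
- A **merge layer** has, for each pair $0\alpha,1\alpha$, a merger with output $\alpha$.

We begin with $s_0$ split layers, where $s_0$ is the least integer such that $2^{s_0}\ge kX$ and $\mu$ divides $\log(2k)+s_0$. We continue in **rounds** of $3\mu$ merge layers followed by $2\mu$ split layers. Once addresses have length $3\mu$, a last round of $3\mu$ merge layers leads to a single **final wire**. There are $O(\log k)$ layers and $k^{O(1)}$ wires.

A connected component of a round is a **junction**. The wires that enter a round, and the final wire, are **tapes**. A **port** is a junction together with a tape that enters or leaves it. A junction has at most $\sqrt w$ ports, and a path meets $O(\log k/\log w)$ junctions.

**States.** For $\rho\in\frac14\mathbb Z$, let
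$$\nu(\rho)=\big\lfloor2^{3\Lambda-|\rho|/w^3}\big\rfloor .$$
A **dial** is a triple $(\rho,h,u)$ with $h\in[\nu(\rho)]$ and $u\in\{-w,\dots,w\}$. An **ordinary move** takes a dial to $(\rho-1,h,u+1)$, provided that this is a dial. These moves arrange the dials in disjoint paths. Let $T$ be the permutation that advances a dial along its path and takes the end of each path back to its start. Note that $T$ preserves $\rho+u$.

A **state** consists of a dial on every wire except the sources, a toggle $\theta\in\{\pm\frac12\}$ at every splitter, and a counter $z\in[P]$ at every port. Let $\Omega$ be the set of all states.

**Tokens.** A **forward token** travels from a source to the final wire and acts as follows.

- At a splitter it leaves on output 0 if $\theta=-\frac12$ and on output 1 otherwise. It then flips $\theta$.
- It applies $T$ to the dial of every wire that it traverses.
- On a tape, it adds 1 to the counter of the upstream port and subtracts 1 from that of the downstream port, modulo $P$, where these ports exist.

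A **backward token** undoes a forward token. It also starts at a source, but it flips each toggle before choosing an output, and it applies the inverse changes.

**Potentials.** Give source $i$ a real value $x_i$, which is its **potential**. The potential of any other wire $e$ is
$$t_e=\begin{cases}t_{e'}+t_{e''}+\rho_e+u_e&\text{if $e$ leaves a merger with inputs }e',e'',\\ (t_{e'}\pm\theta)/2+\rho_e+u_e&\text{if $e$ leaves a splitter with input }e'.\end{cases}$$
The sign is $+$ on output 0 and $-$ on output 1. We increase $x_i$ by 1 with each forward token from source $i$, and decrease it with each backward token.

**Lemma 3.1.** *Tokens act as commuting permutations of $\Omega$. A forward token raises the potentials on its path by 1 and changes no other potential.*

*Proof.* Forward and backward tokens from one source are inverse to each other. At a splitter, the initial toggle and the net number of arriving tokens determine the final toggle and the net numbers on both outputs. Layer by layer, the final state therefore depends only on the net numbers of tokens at the sources.

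For the second claim, recall that $\rho+u$ never changes. At a splitter, $t_{e'}$ rises by 1, and $\theta$ changes by $+1$ if the token leaves on output 0 and by $-1$ otherwise. So $(t_{e'}\pm\theta)/2$ rises by 1 on the output taken and is unchanged on the other. The case of a merger is immediate. ∎

The values $x_0,\dots,x_{k-1}\in[X]$ are the **inputs**. We set $x_i=0$ for $i>k$, and define $x_k$ as the value that makes the potential $t_*$ of the final wire zero.

A **step** changes one input by $\pm1$. It consists of a backward token followed by a forward token, one from that input's source and the other from source $k$. Between the two tokens $t_*=-1$, and afterwards $t_*=0$ again.

**Coarse values.** For a wire $e$ that is not a source, define its **coarse value** $a_e=\rho_e+\eta_e$. Here $\eta_e=u_{e'}+u_{e''}$ at a merger and $\eta_e=(u_{e'}\pm\theta)/2$ at a splitter. For source $i$, put $u_e=0$ and $a_e=x_i$.

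Let $\pi(f,e)$ be the probability that a walk from wire $f$, choosing a random output at each splitter, visits $e$. Induction on the layers gives
$$t_e-u_e=\sum_f\pi(f,e)\,a_f. \tag{1}$$

Suppose that $s$ split layers and $m$ merge layers lead from the layer of $f$ to that of $e$. In the layer of $e$, the walk's address is the last $|e|$ bits of the address of $f$ followed by $s$ random bits. This leaves two cases.

- If $s\ge|e|$, the layer of $f$ is **mixed**, and $\pi(f,e)=2^{-|e|}$ throughout it.
- Otherwise $\pi(f,e)=2^{-s}$ on the $2^m$ wires with a certain address suffix, and $\pi(f,e)=0$ on the others.

The **local state** of a gate consists of its **fine part** $\phi$ and the pairs $(\rho,h)$ of its outputs. The fine part comprises its toggle, if it has one, and the values $u$ of its inputs. The set $\Omega$ is the product of the sets of local states, the range of $u$ on the final wire, and the ranges of the counters.

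In a uniformly random state, coarse values at different gates are therefore independent. They have mean zero by symmetry. They satisfy $|a_e|\le w^5$, because $|\rho_e|\le3\Lambda w^3$ and $|\eta_e|\le2w$.

**Lemma 3.2.** *Fix the inputs and $t_*\in\{0,-1\}$. In a uniformly random state, with probability $1-2^{-\Omega(w^3)}$, every tape $e$ has $|t_e|\le P-1$.*

*Proof.* Let $e$ be a tape other than the final wire, and put $\beta_f=\pi(f,e)-2^{-|e|}$. Applied to the final wire, (1) gives $\sum_fa_f=t_*-u_*$, which is $O(w)$. Hence
$$t_e=\sum_f\beta_fa_f+O(w),$$
where the sum is over all wires.

We claim that $\sum\beta_f^2=O(1)$ in each layer. It is zero in a mixed layer. It is at most 1 in the layer of $e$ and in later layers, where $|f|\le|e|$.

Now consider an earlier layer that is not mixed. Since $e$ enters a round, we have $m\le3s/2$. Since $s<|e|$, we also have $|f|=|e|-s+m\le3|e|/2$. The sum is thus at most $2(2^{m-2s}+2^{|f|-2|e|})\le4$.

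For the sources, $|\beta_f|\le2^{-s_0}$. Eliminate $x_k$ using $\sum_fa_f=t_*-u_*$. This changes every other coefficient by at most $2^{-s_0}$. A layer has at most $2k2^{s_0}\le2^{2s_0}$ wires, so the squares still sum to $O(1)$ per layer. The inputs now contribute at most $2kX/2^{s_0}\le2$.

Thus $t_e$ is $O(w)$ plus a sum of independent mean-zero terms, one for each gate. Their squared bounds add up to $O(w^{10}\log k)=O(w^{11})$. Hoeffding's inequality and a union bound over the tapes finish the proof. ∎

## 4 A Space-Efficient Encoding of the Network

Equation (1) calls for range sums of coarse values, and maintaining such sums costs $O(\log k)$ per change. Fortunately, a token that makes ordinary moves on entering and on leaving a gate changes none of that gate's coarse values. On the output taken, $\eta$ rises by 1 and $\rho$ falls by 1. On the other output, both are unchanged.

The obstacle is that coarse values and fine parts are slightly correlated, so storing them separately would waste space. The next lemma confines the correlation to rare states.

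Call a local state **tame** if $|a_e|\le2\Lambda w^3$ on its outputs. Call a state tame if all its local states are. A uniformly random local state is tame with probability $1-O(2^{-2\Lambda})$.

**Lemma 4.1.** *Consider a gate outside the first split layer. Let $\Phi$ be its set of fine parts, and let $E$ be a set of $\lceil|\Phi|/w\rceil$ further symbols. Tame local states can be encoded injectively by a **clear symbol** in $\Phi\cup E$ and a **slow symbol**, as follows.*

1. *The slow symbol determines the coarse values of the outputs.*
2. *The number of pairs of symbols exceeds the number of local states by a factor of at most $1+O(2^{-\Lambda})$.*
3. *Call a local state **plain** if its clear symbol lies in $\Phi$. In that case the clear symbol is the fine part, and $h_e<\nu(\rho_e\pm1)$ on each output. Replacing the clear symbol by any $\phi'\in\Phi$ encodes the local state with fine part $\phi'$ and the same values $a_e,h_e$.*
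4. *A uniformly random local state is plain with probability $1-O(1/w)$.*

*Proof.* Fix a tame vector $a$ of coarse values, and let $\mathcal R_a$ be the set of local states with these values. Then
$$|\mathcal R_a|=\sum_{\phi\in\Phi}\prod_e\nu(a_e-\eta_e(\phi)).$$
Let $\nu_e$ be the minimum of $\nu(a_e-x)$ over $|x|\le2w+1$, and let $\mathcal H=\prod_e[\nu_e]$. In this window, $\nu$ is at least $2^{\Lambda-1}$ and varies by a factor of $1+O(w^{-2})$. Hence $|\mathcal R_a|\le(1+O(w^{-2}))|\Phi||\mathcal H|$, and so
$$m_a:=\big\lceil|\mathcal R_a|/(|\Phi|+|E|)\big\rceil\le|\mathcal H|.$$

Choose distinct $h^{(0)},\dots,h^{(m_a-1)}\in\mathcal H$. The slow symbols for $a$ are the pairs $(a,j)$ with $j\in[m_a]$. For every $\phi$, the triple $(\phi,a,h^{(j)})$ describes a local state, which we encode by $\phi$ and $(a,j)$. At most $|E|m_a$ members of $\mathcal R_a$ remain. We encode them in any injective way by a symbol of $E$ and a pair $(a,j)$.

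Properties 1 and 3 hold by construction. The fraction of $\mathcal R_a$ that is not plain is at most $|E|/|\Phi|$, which gives Property 4. Rounding up $m_a$ adds only $\operatorname{poly}(w)$ pairs in total, and there are at least $2^{3\Lambda}$ local states. This gives Property 2. ∎

There are $2^{O(\Lambda)}$ local states, so tables encode and decode them in constant time.

**Lemma 4.2.** *Suppose that the sum of the inputs over any dyadic range is available in $O(w)$ time. A tame state can be stored in $\log|\Omega|$ bits plus a negligible amount, so that the following hold.*

- *Any potential can be computed in $O(w^2)$ time.*
- *For a uniformly random state, a token can be applied and its path listed in expected time $O(\log k)$. If the new state is not tame, this is detected.*

*Proof.* Each clear symbol has its own cell, as does the value $u$ of the final wire. The counters of each junction share one cell. For a gate of the first split layer, the slow symbol is the entire local state.

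The slow symbols of each layer are the leaves of a label tree, ordered by reversed address. The label of a node is the sum of the coarse values below it. In a split layer, we keep separate sums for outputs 0 and 1. The space bound follows from Lemmas 2.2 and 4.1.

In each layer, $\pi(\cdot,e)$ is constant on the wires with a certain suffix and zero elsewhere. So (1) needs one label per layer and one dyadic sum of inputs. The value $x_k$ is obtained from the root labels and the sum of all inputs.

We process a token gate by gate. Suppose that a gate is plain, that the token made an ordinary move on entering it, and that $u$ is not extreme on the wire by which it leaves. By Property 3, the next move is also ordinary, and only the clear symbol of the gate changes. In every other case we decode and re-encode the gate through its label tree, in $O(\log k)$ time.

The first two gates on the path cost $O(\log k)$. A later gate needs its label tree only if it or its predecessor is not plain, or if $u$ is extreme on an adjacent wire of the path. The identity of each gate or wire on the path depends only on earlier toggles, which are independent of the coordinates being tested. So each of these events has probability $O(1/w)$. Since $\log k=O(w)$, the expected cost per gate is $O(1)$. ∎

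## 5 From Networks to Funnels

A **hole stack** is a fixed sequence of item cells together with a variable length $c$. Its first $c$ cells are **offered** for use by others.

A **funnel** has $k$ hole stacks as inputs, with lengths $c_0,\dots,c_{k-1}$, and some cells of its own. It stores a fixed number $H$ of items, called **guests**, in its own cells and the offered cells. It leaves unused an output hole stack of length $\sigma+\sum_ic_i$, for a fixed **surplus** $\sigma\ge0$. Its own cells take $(H+\sigma)\log q$ bits plus a negligible amount.

A **step** changes one $c_i$ by $\pm1$. Before a shrinking step, the user of the output must vacate its last offered cell.

The **simple funnel** owns an array with a home for each guest. The first $\sum_ic_i$ guests are assigned to the offered cells by a stable matching, and their homes form the output. A step moves logarithmically many guests in expectation. For large $k$, however, computing which ones is expensive.

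### 5.1 Short inputs

**Lemma 5.1.** *Given the dyadic sums of Lemma 4.2, there is a funnel for $k$ inputs of length less than $X$, with surplus 0 and $k^{O(1)}$ guests. A step takes expected time $O(\log k)$, and a guest can be read or written in time $k^{O(1)}$. For fixed lengths and guests, the funnel fails with negligible probability, and failures are detected.*

*Proof.* The lengths serve as the inputs $x_0,\dots,x_{k-1}$ of the network.

**Guests stored as the state.** Choose $H'$ with $2^\Lambda\le q^{H'}/|\Omega|<2^\Lambda q$. Read $H'$ guests as one integer and divide it by $|\Omega|$. The quotient goes into a cell of size $\lceil q^{H'}/|\Omega|\rceil$. To the remainder we add a uniformly random **pad** modulo $|\Omega|$, and the result names a state $\omega_0$.

Using Lemma 4.2, we store the state $\omega$ obtained from $\omega_0$ by raising the inputs from zero to their current values. By Lemma 3.1, $\omega$ is well defined and uniformly random. We recover the guests by undoing at most $kX$ steps. The space is $H'\log q$ bits plus a negligible amount.

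The funnel also owns an array for each junction, with $6P$ item cells per port, and an array of $kX$ item cells for source $k$. It has one more guest for each of these cells. We now place these guests.

**Tapes.** Each tape $e$ other than the final wire is assigned a fixed sequence of $6P$ guests. The first $3P+\lfloor t_e\rfloor$ of them lie upstream and the rest lie downstream. We view each side as a stack whose top is at the cut. The final wire is assigned $3P$ guests, all upstream, except that one is held in a register while $t_*=-1$.

A token moves one guest across each tape on its path. So each junction on the path pushes onto one of its stacks and pops from another.

**Junctions.** Consider a port whose stack has length $h$ and whose counter is $z$. From the bottom up, split the stack into:

- a remainder of $(h-z)\bmod P$ guests;
- $d=\lfloor(h-z)/P\rfloor$ **chunks** of $P$ guests;
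- $z$ **loose** guests.

Tokens never change the remainder, and they change $d$ only when $z$ wraps around.

The funnel **fails** if $\omega$ is not tame or if some port has $d\notin\{0,\dots,4\}$. By Lemma 3.2, this has negligible probability. If it does not fail, every cut lies strictly inside its tape, apart from the final wire.

Let $Z$ be the sum of a junction's counters. Its loose guests occupy the first $Z$ cells of its array, according to a stable matching. The counters take $O(\sqrt w\log w)$ bits, so this matching can be tabulated.

The chunks fill the cells that follow, according to a second stable matching. Its bins are runs of $P$ cells that start at positions congruent to $Z$ modulo $P$. Neither $Z\bmod P$ nor the number of occupied cells is changed by a token.

**Sources.** The upstream sides of the tapes entering the first round belong to the sources. Source $i<k$ occupies its $x_i$ offered cells. Source $k$ occupies the first $kX-\sum_{i<k}x_i$ cells of its array. The rest of that array, read backwards, is the output stack.

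The $j$-th last occupied cell of a source holds the top upstream guest of a certain tape, namely the one on which the $j$-th of a sequence of backward tokens from that source would enter the first round. Splitters alternate, so any $2^{s_0}\ge kX$ consecutive tokens from one source use distinct such tapes. Other sources do not affect these splitters. Hence a token just pushes or pops one cell at its source.

**The remaining guests.** The sources occupy exactly $kX$ cells. So the guests not yet placed are exactly as numerous as the junction cells not yet used. Neither set is changed by a step, and we match the two in order.

**Time.** The layout is a function of $\omega$ and the inputs, and can be computed in $k^{O(1)}$ time. This gives access to any guest. Writing one of the first $H'$ guests rebuilds the funnel.

For a step, we apply each token by Lemma 4.2 and then visit the junctions on its path. If no counter wraps around at a junction, the table lists the loose guests that move. Their expected number is $O(\log w)$.

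A counter wraps with probability $O(1/P)$. In that case we compute the potentials of the junction's tapes, test for failure, and recompute the chunk matching, all in $O(P)$ time. The loose matching changes by $O(P)$ balls and bins, and the chunk matching by $O(1)$. So the guests can be moved in expected time $O(P\log w)$.

Each of the $O(\log k/\log w)$ junctions on the path therefore costs $O(\log w)$ in expectation. ∎

### 5.2 Long inputs

**Lemma 5.2.** *There is an absolute constant $\kappa\ge1$ with the following property. For every constant $D$ and every $\Delta\le k^D$, there is a funnel for $k$ inputs of length at most $2\Delta$ that has at most $\Delta k^\kappa$ guests. A step takes expected time $O(\log k)$, and a guest can be read or written in time $k^\kappa$. For fixed lengths and guests, the funnel fails with negligible probability, and failures are detected.*

*The funnel expresses each length in $O(1)$ digits. The caller must supply the changed length and the total of each digit, and must provide dyadic sums of digits in $O(w)$ time.*

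*Proof.* Let $U_0=1$ and $U_j=k^{3+j}$ for $j\ge1$. Let $J\ge1$ be least with $U_J\ge2\Delta$. Put $o_i$ new cells in front of input $i$, where $o_i$ is uniform in $[U_J]$. The surplus is $\sum_io_i$. Write
$$c_i+o_i=\sum_{j=0}^Jd_{ij}U_j,\qquad d_{i0}<X,\qquad d_{ij}<k\ \ (j\ge1).$$
Cut the offered cells of input $i$ accordingly, into $d_{iJ}$ runs of $U_J$ cells, then $d_{i,J-1}$ runs of $U_{J-1}$ cells, and so on.

Digit 0 goes to the funnel of Lemma 5.1. Each digit $j\ge1$ goes to a simple funnel that treats $U_j$ cells as one. Its matching has at most $k^2$ balls and is recomputed at every step, so a step costs $O(k^4+U_j\log k)$ in expectation.

The $J+1$ outputs go to one last simple funnel. Its input lengths take $O(L)$ bits, so its matching is tabulated, and a step costs $O(\log k)$ in expectation.

A step of the whole funnel changes digit $j$ with probability $1/U_j$. If $j$ is the highest digit that changes, we carry out the change by steps of the component funnels, doing all shrinking steps first. Meanwhile the last funnel uses working space in place of any output cells that it needs only temporarily. The expected cost is $O(U_j\log k)$. Summing over $j$ gives $O(\log k)$.

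There are $\Delta k^{O(1)}$ guests, and each can be accessed in time $k^{O(1)}$. Neither exponent depends on $D$. ∎

## 6 The Record Store

We now prove Proposition 2.3.

### 6.1 The layout

**Blocks.** Put $\gamma=1/(10\kappa)$, and let $\lambda$ be a power of two between $w^{1/4}$ and $w^{1/2}$. Let $g_0$ be the least power of $\lambda$ that is at least $w^{2/\gamma}$. Let $k_s$ be the largest power of two not exceeding $g_s^\gamma$, and put
$$g_{s+1}=k_sg_s,\qquad\Delta_s=\lceil g_s^{0.6}\rceil .$$
Let $B=g_r$ be the first $g_s$ that is at least $2^{5L}$. Then $B=2^{O(L)}$, $g_0\ge w^{20}$, and every $k_s\ge w$.

Arrange the records in a $\sqrt N\times\sqrt N$ matrix. Rotate each row by an independent uniform amount, and then rotate each column likewise. A **block** is an aligned run of $B$ entries in a row of the result.

Build a complete binary tree over each block. Its nodes with $g_s$ records are on **level** $s$, and those on level 0 are **base groups**.

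**Loads.** The store has $Y=n-n_T$ units of loan, which we deal to the blocks in round-robin order. A node with share $y$ gives $\lceil y/2\rceil$ to its left child and $\lfloor y/2\rfloor$ to its right child, down to the base groups. Changing $Y$ by one changes the shares along a single path.

The **load** of a node is its share plus the total length of its records. The **slack** of a node $v$ on level $s$ is
$$c_v=bg_s+\Delta_s-\operatorname{load}(v).$$
We require $0\le c_v\le2\Delta_s$. Violations are treated in Section 6.2.

**Base groups.** View a base group as a $\lambda$-ary tree of constant depth. Each node of this tree merges the arrays of its children into one array by a stable matching. The matching depends only on the $\lambda$ lengths, so it can be tabulated. Let $x$ be the length of the resulting array, and let $y$ be the group's share.

The group has $M=bg_0-\Delta_0$ **logical cells** and an overflow array of $2\Delta_0$ item cells. They are used as follows.

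- The last $\min(y,M)$ logical cells belong to the loan array, in the order in which the units were dealt. They start at zero.
- Each position $\tau<M-y$ of the merged array is in logical cell $\tau$.
- The positions in $[M-y,x)$ are matched to the last $x+y-M$ cells of the overflow array, by a stable matching tabulated on $(x,y)$. Negative positions hold dummy zeros.

The unused cells of the overflow array form a hole stack of length $c_v$. The loan array has $\min(Y,MN/g_0)\ge(1-w^{-2})Y$ entries, and the logical cell of any entry can be computed in constant time.

**Higher levels.** A node $v$ on level $s+1$ feeds the hole stacks of its $k_s$ descendants on level $s$ into the funnel of Lemma 5.2. If the surplus is $\sigma$, the output has length
$$\sigma+k_s\Delta_s-\Delta_{s+1}+c_v .$$
The first $\sigma+k_s\Delta_s-\Delta_{s+1}$ output cells are thus always free, and we do not allocate them. The remaining cells are the hole stack of $v$. The hole stack of the root is left unused.

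The guests of all these funnels are logical cells. Number the logical cells of the block and apply a random cyclic shift. The first ones become guests, and each of the others gets an item cell of its own.

A fixed logical cell is a guest on level $s+1$ with probability at most $\Delta_sk_s^\kappa/g_{s+1}$. So there are enough logical cells, and the expected time to access one is
$$O(1)+\sum_s\frac{\Delta_sk_s^{2\kappa}}{g_{s+1}}=O\Big(1+\sum_sg_s^{-0.2}\Big)=O(1).\tag{2}$$
Logical cells are never offered as holes, so these accesses do not recurse.

**Headers.** The headers of a block are the leaves of a label tree. Inside a base group, the label of a node lists the total lengths of its descendants on the next lower layer of the $\lambda$-ary tree. Above the base groups, a node's label gives its total record length and, for the funnel in whose range it lies, the sum of each digit over the inputs below it. All labels have fewer than $\Lambda$ bits.

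The labeling functions in a subtree depend on the share of its root, so we keep tables for every possible share. When $Y$ changes, we decode one path with the old tables and encode it with the new ones. This is possible because the cell alphabets in Lemma 2.2 do not depend on the labeling functions.

The label tree supplies everything that the matchings and funnels need. During a step only one input of a funnel is changing, so intermediate sums differ from stored sums by a known amount.

All blocks share their matchings, offsets $o_i$ and cyclic shift. Blocks in the same run of $B$ columns also share their pads, while different runs have independent pads. These random choices take $O(n^{0.6})$ words.

### 6.2 The failure mode

Call a block **bad** if some slack is out of range or some funnel fails.

**Claim 6.1.** *Fix the records and the loan array. With probability $1-2^{-n^{\Omega(1)}}$, the row rotations are such that each block is bad with negligible probability over the column rotations and pads. The same holds for the block containing a given record.*

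*Proof.* After the rows are rotated, the total length in a column is a sum of $\sqrt N$ independent terms of size $O(L)$. By Hoeffding's inequality, with the stated probability, every column has average length $n_T/N\pm1/B$.

The records of a level-$s$ node are then independent uniform samples from $g_s$ columns. Its share is $Yg_s/N\pm2$, so its expected load is $bg_s\pm O(1)$. Its slack is out of range with probability
$$\exp\big(-\Omega(g_s^{0.2}/L^2)\big)=2^{-\Omega(w^2)}.$$
Conditioning on the rotation of one column affects only one sample, so the same bound holds for the block of a given record.

The lengths and guests of a funnel do not depend on any pad. Hence each funnel fails with negligible probability. There are $2^{O(L)}$ nodes in a block, so a union bound completes the proof. ∎

A bad block is stored uncompressed, in a slot of $O(BL)$ words at the end of memory. Every block has a pointer to its slot, and we keep the slots contiguous by moving the last one into any gap.

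If an operation meets a failure, we undo it, decode the block, and apply the operation to the uncompressed copy. After every change to an uncompressed block, we try to encode it again. Both procedures take $2^{O(L)}$ time. Thus a block occupies a slot exactly when it is bad.

### 6.3 Putting the pieces together

**Time.** To read a record, we decode its path in the label tree and access $O(L)$ items. By (2), this takes expected time $O(L)$.

To lengthen a record, we first decrease $Y$. To shorten one, we increase $Y$ afterwards. The resulting temporary change of one in $n_T+Y$ does not affect Claim 6.1. Each such update therefore changes the loads along two paths by one.

For each path, the matchings in the base group move $O(\log w)$ items in expectation, and the funnel on each level takes one step. When slack shrinks, we work from the root down, and when it grows, from the base up. The label tree is updated together with the funnels. The funnels cost
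$$\sum_sO(\log k_s)=O(\log B)=O(L).$$

The logical cells that are accessed do not depend on the cyclic shift, so (2) applies to each access. An operation passes through at most $2^{O(L)}$ intermediate contents and network states. Each fails with negligible probability, so the failure mode adds $o(1)$ expected time. The same argument gives expected time $O(1)$ for the loan array.

**Space.** The logical cells and overflow arrays of a base group account for $bg_0+\Delta_0$ items. A funnel on level $s+1$ takes the space of its guests, which are already counted, plus its surplus. After we subtract its unallocated cells, it changes the total by $\Delta_{s+1}-k_s\Delta_s$ items. These terms telescope, so a block takes
$$B\log F+(bB+\Delta_r)\log q$$
bits plus a negligible amount. The terms $\Delta_r\log q$ and the pointers add up to $O(nwB^{-0.4})=O(n2^{-L})$ bits.

Finally, condition on the row rotations and on the randomness shared by all blocks. The $\sqrt N/B$ runs of columns are then independent. By Claim 6.1 and Hoeffding's inequality, with probability $1-2^{-n^{\Omega(1)}}$ the fraction of bad blocks is $O(2^{-\Lambda/2})$. Their slots take $O(n2^{-L})$ bits, as do the tables, random choices and working space. This proves Proposition 2.3. ∎

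## 7 Proof of Theorem 1.1

Put $L=\lceil6\log(wn/R)\rceil$. For small enough $\varepsilon$, this satisfies the conditions of Section 2. Let
$$b=8L,\qquad q_2=2^\Lambda,\qquad q_1=\lceil U/(nq_2)\rceil,\qquad q=q_1q_2 .$$
Then $q_1\ge2^\Lambda$ and $U/n\le q\le(1+2^{-\Lambda})U/n$.

Divide the universe into $N=n/b$ **buckets** of $bq$ consecutive keys. A run of $2^L$ consecutive buckets is a **district**. Within a bucket, write a key as a triple (group, high, low) in $[b]\times[q_1]\times[q_2]$, ordered lexicographically. An item is a pair (high, low).

Let $C$ be a large constant. A bucket becomes **heavy** when it would exceed $2Cb$ keys, and becomes **light** again when it falls to $Cb$ keys.

**Lemma 7.1.** *A set of $1\le m\le2Cb$ keys from one bucket can be encoded as $m$ items and a tag that has at most $b^m/m!+m+2$ values. Given $m$, encoding and decoding take $O(L)$ time.*

*Proof.* Let $(m_1,\dots,m_b)$ be the histogram of the groups. There are $2^{O(L)}$ histograms, which is at most $\min(q_1,q_2)$.

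First suppose that no two keys agree in both group and high part. List the low parts in key order. Let $G=\prod_jm_j!$, and write the first low part as $p+Gp'$ with $0\le p<G$. List the high parts group by group, letting $p$, read as a sequence of Lehmer codes, specify the order within the groups.

By the multinomial theorem, the number of possible pairs (histogram, $p'$) is at most
$$\sum_{\text{histograms}}\lceil q_2/G\rceil\le q_2\,b^m/m!+q_2 .$$
Divide the index of our pair by $q_2$. The remainder overwrites the first low part. The quotient is the tag, and has at most $b^m/m!+2$ values. The decoder recovers the histogram and $p'$ from these two numbers, and then recovers $p$ from the order of the high parts.

Now suppose that keys $j$ and $j+1$, in sorted order, agree in group and high part. List the high and low parts in key order, and overwrite the high part of key $j+1$ with the histogram. One of $m$ further tags records $j$.

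The index of a pair is computed from a table of prefix sums over histograms, and inverted by binary search in $O(L)$ time. Since $p<q_2$, we may cap $G$ at $q_2$, and all numbers fit in $O(1)$ words. Sorting and Lehmer codes take $O(m)$ time with a dynamic fusion node, which supports insertion, deletion, rank and select on $w^{O(1)}$ keys in constant time [PT14]. ∎

**Light buckets.** Each bucket has a record in the store of Proposition 2.3. It also has a **direct cell** of $4L$ bits in an ordinary array. A nonempty light bucket keeps its items in the record and the low $4L$ bits of its tag in the direct cell. The header gives $m$ and the rest of the tag. Two further headers, of length zero, mark empty and heavy buckets. Therefore
$$F\cdot2^{4L}\le\sum_{m=1}^{2Cb}\Big(\frac{b^m}{m!}+m+2+2^{4L}\Big)+2^{4L+1}\le e^b(1+2^{-L}).$$

Since $\binom Un\ge(U-n)^n/n!$, the store and the direct cells together take at most
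$$n\log e+n\log q+O(n2^{-L})\le\log\binom Un+O(n2^{-L})$$
bits. An update decodes and re-encodes one bucket in expected time $O(L)$.

**Finding a neighboring bucket.** Call a bucket **vacant** if it is empty or heavy. Its direct cell is then unused. In each district, we keep the vacant buckets in an AVL tree with subtree sizes, using their own direct cells as the nodes. A node needs only $3L+O(1)$ bits.

The subtree sizes let us rank and select among the non-vacant buckets of a district in $O(L)$ time. A van Emde Boas tree [vEB77] records which districts have a non-vacant bucket. It and the roots of the AVL trees take $O(N/2^L)$ words. So we can find the predecessor or successor among the light keys by reading at most two records, in expected time $O(L+\log\log n)=O(L)$.

**Heavy buckets.** Cut the keys of each heavy bucket into **pages** of between $Cb$ and $4Cb$ consecutive keys. Pages are split and merged like the leaves of a B-tree. Divide the bucket's range into $32b$ intervals of size $q/32$. A page with $m$ keys stores:

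- the offset of each key in its interval, in at most $\log q-4$ bits;
- the nondecreasing interval numbers in unary, in $m+32b$ bits;
- $O(L)$ bits giving its bucket's number in the district, its first interval number, and three local pointers.

For large $C$, this is at most $m(\log q-2)$ bits. A page can be rewritten in $O(L)$ time, and a key can be compared with its first key in $O(1)$ time.

Group the pages of each district into **chapters** of at most $2^L$ consecutive pages. We split and merge chapters so that there are $O(n/2^L)$ of them in all, at amortized cost $O(L)$ per update. A y-fast trie [Wil83] finds the chapter of a key in $O(\log\log n)$ time, using $O(1)$ words per chapter.

Within a chapter, the pages form an AVL tree. Pages with the same number of keys are stored consecutively in one resizable array, where a gap is filled by moving the last page. A local pointer names an array of the chapter and an index in it. Operations on heavy keys thus take amortized expected time $O(L)$.

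There are $K=O(nL/2^L)$ such arrays. By [KLZ26, Lemma 6.1], $K$ resizable arrays of total size at most $V$ bits can share one memory with overhead $O(\sqrt{VK\log V}+K\log V)$, at constant amortized time per word access or resize. With $V=O(nw)$, the overhead is $O(nw^22^{-L/2})$ bits.

We allocate that many bits separately and continue this memory in the loan array, using $\lfloor\log q\rfloor$ bits per entry. There are at most $n-n_T$ heavy keys, and
$$(1-w^{-2})(n-n_T)(\log q-1)\ge(n-n_T)(\log q-2),$$
so the loan array always suffices. The accesses to it do not depend on the store's random choices, so each takes expected constant time.

When a bucket changes between light and heavy, we first remove its keys from one structure and then insert them into the other. This costs $O(L^2)$ and happens at most once per $\Omega(L)$ updates to the bucket.

A query combines the answers from the light and the heavy keys. Every operation takes time $O(L)=O(\log\log n+\log(n/R))$, in the sense stated in the theorem. The redundancy is $O(nw^22^{-L/2})=O(R/w)$, which is at most $R$. ∎

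## 8 Open Questions and Directions for Future Work

1. **Rank and select.** We permute the buckets at random to keep the loads concentrated, so our label trees do not sum the buckets in key order. Can rank and select be supported in time $O(\log n/\log\log n+\log(n/R))$?

2. **Smaller redundancy.** Our tables and random choices have polynomial size. Is time $O(\log n)$ possible on the word RAM with redundancy $n^{o(1)}$?

3. **Faster queries.** Our queries are as slow as our updates. How fast can they be when the update time is optimal?

4. **Resizing and worst-case bounds.** Can the same tradeoff be achieved in terms of the current number of keys, or with worst-case operation times?
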